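\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\berg}{\mu_k^{\mathrm{Berg}}}
\newcommand{\bdiag}{\mu_k^{\mathrm{Berg},\Delta}}

\title{Sharp localization of the Bergman kernel\\
and the failure of the Nevai condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
For a big line bundle $L$ on a compact complex manifold, we show that the
off-diagonal Bergman measure of $L^k$ has second moment $O(1/k)$ about the
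diagonal. The rate is optimal, and the constant depends neither on the
reference measure nor on the metric. On projective space we find the best
constant and all extremal measures. We then show that the pointwise form of
localization is false: the Nevai condition can fail almost everywhere for a
Bernstein-Markov measure on an interval. This disproves a conjecture of
Breuer, Last and Simon. Applications to Toeplitz operators and determinantal
processes are given.

\tableofcontents

\section{Introduction}

This paper determines how far from the diagonal a Bergman kernel can spread
when the measure defining it is arbitrary.

Let $X$ be a compact connected complex manifold of dimension $n\ge1$, and let
$d$ be the distance of a Riemannian metric on $X$. Let $L$ be a big line
bundle, so that $n_k:=\dim H^0(X,L^k)\ge ck^n$ for some $c>0$ and all large
$k$. Given a continuous metric $h^L$ on $L$ and a finite positive Borel measure
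$\mu$ on $X$, denote by $V_k$ the image of $H^0(X,L^k)$ in $L^2(\mu,L^k)$, and
put $r_k:=\dim V_k$. The \emph{Bergman kernel} is
$B_k(x,y):=\sum_i s_i(x)\,s_i(y)^*$, where $(s_i)$ is an orthonormal basis of
$V_k$. When $r_k>0$, we set
\begin{equation}
 \berg:=\frac1{r_k}|B_k(x,y)|^2\,d\mu(x)\,d\mu(y),\qquad
 \bdiag:=\frac1{r_k}B_k(x,x)\,d\mu(x).
\end{equation}
These are probability measures, and the second is the marginal of the first on
either factor.

Finski \cite[Theorem 1.1]{Fin} proved that if $\mu$ does not give full mass to
a pluripolar set, then $\berg(K)\to0$ for every compact $K\subset X\times X$
disjoint from the diagonal. His proof gives no rate. We remove the
pluripotential hypothesis and obtain the optimal rate, uniformly in the data.

We call $\mu$ \emph{admissible in degree $k$} if $r_k=n_k>0$, or if $L$ is
ample and $r_k>0$. The equality $r_k=n_k$ says only that the $L^2$-product on
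$H^0(X,L^k)$ is positive definite. It holds for all $k$ if the support of
$\mu$ lies in no proper analytic subset, and in particular under the hypothesis
of \cite{Fin}.

\begin{thm}\label{thm_main}
There is $C>0$, depending only on $(X,L,d)$, such that for all $k\ge1$, all
$h^L$ and all $\mu$,
\begin{equation}\label{eq_main1}
 \iint d(x,y)^2\,|B_k(x,y)|^2\,d\mu(x)\,d\mu(y)\le Ck^{n-1}.
\end{equation}
If $\mu$ is admissible in degree $k$, then for every $\delta>0$,
\begin{equation}\label{eq_main2}
 \int d(x,y)^2\,d\berg\le\frac Ck,\qquad
 \berg\{d(x,y)\ge\delta\}\le\frac{C}{k\delta^2}.
\end{equation}
\end{thm}

\begin{rem}
a) The order $1/k$ is optimal in both estimates of \eqref{eq_main2}, and
admissibility cannot be dropped; see Section \ref{sect_ex}. The measure and the
metric may vary arbitrarily with $k$, so the boundedness assumption on
sequences of measures in \cite[\S4.3]{Fin} is not needed.

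b) For volume forms and smooth positive metrics, much finer estimates are
known \cite{MMoff}. On the real line, \eqref{eq_main1} for a fixed compactly
supported unweighted measure follows from the Christoffel-Darboux formula,
cf.\ \cite{BLS,BD}. The closest quantitative results beyond this are those of
Berman and Ortega-Cerd\`a \cite[Theorem 17]{BO} for totally real supports, and
of Finski \cite[Remark 1.2 and Theorem 2.8]{Fin} for measures supported away
from a divisor. Like Simon \cite{SimW}, they estimate a Hilbert-Schmidt norm
through a rank, and we keep this idea. The difference is that we multiply by
all the sections of a very ample bundle at once, rather than by a meromorphic
function. No divisor then has to be avoided.
\end{rem}

On projective space the problem has an exact answer. For $x,y\in\PP^n$, define
$\vartheta(x,y)\in[0,\pi/2]$ by $\cos\vartheta=|\langle x,y\rangle|/(|x||y|)$.
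Let $v$ be the unitarily invariant probability measure. A probability measure
on $\PP^n$ is a \emph{$q$-design} if, for the Fubini-Study metric, it induces
the same $L^2$-product on $H^0(\PP^n,\mathscr O(q))$ as $v$.

\begin{thm}\label{thm_proj}
Let $X=\PP^n$ and $L=\mathscr O(1)$. For all $h^L$, all $\mu\ne0$, and all
$k\ge0$, $m\ge1$,
\begin{equation}\label{eq_proj1}
 \int\cos^{2m}\vartheta\;d\berg\ge\binom{n+k}{n}\Big/\binom{n+k+m}{n},
\end{equation}
with equality for the Fubini-Study metric and $\mu=v$. In particular,
\begin{equation}\label{eq_proj2}
 \int\sin^2\vartheta\;d\berg\le\frac{n}{n+k+1}.
\end{equation}
For the Fubini-Study metric and a probability measure $\mu$, equality holds in
\eqref{eq_proj2} if and only if $\mu$ is a $(k+1)$-design.
\end{thm}

Thus the Fubini-Study kernel is the \emph{least} localized one. For $k=0$,
\eqref{eq_proj1} is the Welch bound \cite{Welch}.

These estimates are averaged over $x$, and one would like to remove the
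average. Let $\mu$ have compact infinite support in $\R$. Its orthonormal
polynomials satisfy $xp_j=a_{j+1}p_{j+1}+b_{j+1}p_j+a_jp_{j-1}$, and the kernel
is $B_k(x,y)=\sum_{j\le k}p_j(x)p_j(y)$. The \emph{Nevai condition} holds at
$x$ if the probability measures
\[
 \mu_k^x:=B_k(x,x)^{-1}B_k(x,y)^2\,d\mu(y)
\]
converge weakly to $\delta_x$. Nevai \cite{Nev} proved it at all points of
$[-2,2]$ when $a_j\to1$ and $b_j\to0$. Breuer, Last and Simon showed that it
can fail on a set of positive Lebesgue measure. They conjectured that it always
holds $\mu$-almost everywhere \cite[Conjecture 1.4]{BLS}; see also
\cite[\S4.2]{Fin}.

\begin{thm}\label{thm_nevai}
There is a Bernstein-Markov probability measure $\mu$ with support $[-2,2]$
for which the Nevai condition fails at $\mu$-almost every point. Its
recurrence coefficients satisfy
\begin{equation}\label{eq_cesaro}
 b_j=0,\qquad \tfrac14\le a_j\le1,\qquad
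 \lim_{N\to\infty}\frac1N\sum_{j=1}^N(1-a_j)=0 .
\end{equation}
In fact, a Baire generic sequence satisfying \eqref{eq_cesaro}, for the metric
\eqref{eq_metric}, gives such a measure.
\end{thm}

\begin{rem}
Here Bernstein-Markov means that $\sup_{[-2,2]}B_k(x,x)=e^{o(k)}$. We make no
claim that the measures of Theorem \ref{thm_nevai} satisfy the hypothesis of
\cite[Theorem 1.1]{Fin}. For planar measures satisfying that hypothesis, the
question in \cite[\S4.2]{Fin} has an elementary negative answer. Indeed, for
the area measure of the unit disc and $|x|<1$, the functions $B_k(\cdot,x)$
converge in $L^2$, so $\mu_k^x$ has an absolutely continuous limit. On the
real line the absolutely continuous part behaves differently: there the Nevai
condition is a consequence of sine-kernel universality, see \cite{BD,ELS}.
\end{rem}

We now turn to applications. For a bounded real function $f$, the Toeplitz
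operator $T_k(f)$ is the compression to $V_k$ of multiplication by $f$. We use
the normalized Schatten norms $\|A\|_p:=(r_k^{-1}\Tr|A|^p)^{1/p}$, and $C$ is
the constant of Theorem \ref{thm_main}.

\begin{thm}\label{thm_toep}
Let $\mu$ be admissible in degree $k$. For real Lipschitz functions $f,g$ on
$X$ and $\Phi\in\mathscr C^2(\R)$,
\begin{align}
 \|T_k(f)T_k(g)-T_k(fg)\|_1&\le\frac{C}{2k}\Lip(f)\Lip(g),\label{eq_toep1}\\
 \Big|\frac1{r_k}\Tr\Phi(T_k(f))-\int\Phi(f)\,d\bdiag\Big|
 &\le\frac{C}{4k}\sup|\Phi''|\,\Lip(f)^2.\label{eq_toep2}
\end{align}
\end{thm}

In particular, $k[T_k(f),T_k(g)]$ is bounded in $\|\cdot\|_1$. By uniform
approximation and the bound $\|A\|_p^p\le\|A\|^{p-1}\|A\|_1$, the asymptotic
algebra property \cite[Theorem 1.7]{Fin} for continuous symbols holds uniformly
over all admissible measures.

Since Theorem \ref{thm_main} is uniform, it can be applied along a path of
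measures. This gives the next result, whose first part improves
\cite[Theorem 1.5]{Fin}.

\begin{thm}\label{thm_var}
Let $\mu$ be admissible in degree $k$, and let $g:X\to\R$ be $1$-Lipschitz.

\noindent a) Let $f$ be a bounded real Borel function, and let $\nu_k$ be the
diagonal Bergman measure of $e^f\mu$. Then
\[
 \Big|\int g\,d\nu_k-\int g\,d\bdiag\Big|\le
 \min\Big\{\sqrt{\frac{C(\sup f-\inf f)}{2k}},\ \frac{C\Lip(f)}{2k}\Big\}.
\]
b) Let $(x_1,\dots,x_{r_k})$ have the law
$\frac1{r_k!}|\det(s_i(x_j))|^2\,d\mu^{\otimes r_k}$. Then for all $\delta>0$,
\[
 \operatorname{Prob}\Big\{\Big|\frac1{r_k}\sum_i g(x_i)-\int g\,d\bdiag\Big|
 \ge\delta\Big\}\le2\exp\big(-k\,r_k\,\delta^2/C\big).
\]
\end{thm}

\begin{rem}
When $r_k=n_k$, the speed in b) is $k^{n+1}$. This is the speed of Berman's
large deviation principle for Bernstein-Markov measures \cite{BerLD}. The
general inequality of Breuer and Duits \cite{BD} gives speed $k^n$ for fixed
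$\delta$.
\end{rem}

Theorems \ref{thm_main} and \ref{thm_proj} are proved in Section
\ref{sect_loc}. Section \ref{sect_nevai}, which can be read independently,
contains the proof of Theorem \ref{thm_nevai}. The applications are derived in
Section \ref{sect_appl}.

\section{Uniform localization along the diagonal}\label{sect_loc}

We first test Theorem \ref{thm_main} on examples. We then prove an inequality
valid on any measure space, and deduce Theorems \ref{thm_main} and
\ref{thm_proj} from it.

Two conventions are used below. First, replacing $(h^L,\mu)$ by
$(e^{-\phi}h^L,e^{k\phi}\mu)$ changes neither $r_k$ nor $\berg$. So in a fixed
degree we may choose $h^L$ as we like. Second, we trivialize Hermitian line
bundles by Borel frames of unit length, and regard sections as functions.

\subsection{Examples showing optimality}\label{sect_ex}

\textbf{Example 1.} Let $L$ be any big line bundle, $h^L$ smooth, and $\mu$ a
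smooth positive volume form. The submean inequality on balls of radius
$k^{-1/2}$ gives $B_k(y,y)\le C_1k^n$. Since
$|B_k(x,y)|^2\le B_k(x,x)B_k(y,y)$, we get
\[
 \berg\{d\le\epsilon k^{-1/2}\}\le
 C_1k^n\sup_x\mu\{y:d(x,y)\le\epsilon k^{-1/2}\}\le C_2\epsilon^{2n}.
\]
Choose $\epsilon$ with $C_2\epsilon^{2n}\le1/2$. Then
$\int d^2\,d\berg\ge\epsilon^2/(2k)$. So \eqref{eq_main1} and the first bound
in \eqref{eq_main2} have the right order for every $(X,L)$.

\medskip\noindent
\textbf{Example 2.} We extend the circle example of \cite[\S2.1]{Fin} to all
dimensions. Let $\mu$ be the Haar probability measure of the torus
$\mathbb T^n\subset\C^n\subset\PP^n$, with the Fubini-Study metric on
$\mathscr O(1)$. On the torus,
$|B_k(x,y)|=|\sum_{|\alpha|\le k}x^\alpha\bar y^\alpha|$. Let $K$ be the set of
$(x,y)\in\mathbb T^n\times\mathbb T^n$ with
$\operatorname{Re}(x_1\bar y_1)\le0$. Parseval's identity in the last $n-1$
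variables writes $n_k\,\berg(K)$ as a sum of $\binom{n+k-1}{n-1}$ terms of the
form
\[
 \int_{\pi/2}^{3\pi/2}\Big|\frac{1-e^{ij\theta}}{1-e^{i\theta}}\Big|^2
 \frac{d\theta}{2\pi}\ge\frac14\Big(1-\frac2\pi\Big)>\frac1{12},\qquad j\ge1.
\]
Hence $\berg(K)\ge n/(12(n+k))$.

\medskip\noindent
\textbf{Example 3.} Blow up a point of a projective manifold of dimension at
least $2$, and pull back a very ample Hermitian line bundle. If $\mu$ is a
probability measure on the exceptional divisor, then $r_k=1$ and
$\berg=\mu\otimes\mu$ for all $k$. So \eqref{eq_main2} can fail without
admissibility.

\subsection{A trace inequality}

Let $(\Omega,\mu)$ be a finite measure space. Let $V\subset L^2(\mu)$ be a
subspace of finite dimension $r\ge1$, with orthonormal basis $e_1,\dots,e_r$
and kernel $B(x,y)=\sum e_i(x)\overline{e_i(y)}$. Let
$u=(u_0,\dots,u_N):\Omega\to\C^{N+1}$ be measurable, with $|u|=1$ everywhere.
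Denote by $V^{(q)}$ the span of the spaces $u^\alpha V$, $|\alpha|=q$, and put
$\rho_q:=\dim V^{(q)}$.

\begin{prop}\label{prop_key}
We have
\begin{equation}\label{eq_key1}
 \iint|B(x,y)|^2\,|\langle u(x),u(y)\rangle|^2\,d\mu\,d\mu\ge\frac{r^2}{\rho_1}.
\end{equation}
Equality holds if and only if
$Q:=\sum_{i,j}\langle\,\cdot\,,u_je_i\rangle\,u_je_i$ equals
$(r/\rho_1)\,\mathrm{Id}$ on $V^{(1)}$. Moreover,
\begin{equation}\label{eq_key2}
 \iint|B(x,y)|^2\big(1-|\langle u(x),u(y)\rangle|^2\big)\,d\mu\,d\mu
 \le r\Big(1-\frac r{\rho_1}\Big)\le\rho_1-r.
\end{equation}
\end{prop}

\begin{proof}
The operator $Q$ is non-negative with range $V^{(1)}$. Its trace is
$\sum_{i,j}\|u_je_i\|^2=r$, because $|u|=1$. Its Schwartz kernel is
$B(x,y)\langle u(x),u(y)\rangle$, so the left side of \eqref{eq_key1} is
$\Tr Q^2$. The Cauchy-Schwarz inequality for the $\rho_1$ non-zero eigenvalues
gives $(\Tr Q)^2\le\rho_1\Tr Q^2$, with equality exactly when they all
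coincide. Subtracting \eqref{eq_key1} from $\iint|B|^2=r$ gives the first
inequality in \eqref{eq_key2}. The second is equivalent to $(\rho_1-r)^2\ge0$.
\end{proof}

When $V$ consists of the constants, this is the operator proof of the Welch
bound, cf.\ \cite{DHC}. To treat degenerate measures we need the following weak
form of Macaulay's bound on Hilbert functions \cite{Mac}.

\begin{lem}\label{lem_mac}
We have $(q+1)\rho_{q+1}\le(q+N+1)\rho_q$. If $r=1$ and equality holds, then
$\rho_q=\binom{N+q}{N}$ and $\rho_{q+1}=\binom{N+q+1}{N}$.
\end{lem}

\begin{proof}
Order the pairs $(i,\alpha)$ with $|\alpha|=q$ lexicographically. Let $S_q$ be
the set of pairs for which $u^\alpha e_i$ is not a linear combination of its
predecessors, so that $\#S_q=\rho_q$. Write $1_j$ for the $j$-th unit
multi-index. Multiplying a linear relation by $u_j$ shows that
$(i,\alpha+1_j)\in S_{q+1}$ implies $(i,\alpha)\in S_q$. Therefore
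\[
 (q+1)\rho_{q+1}=\sum_{(i,\beta)\in S_{q+1}}\sum_j\beta_j
 \le\sum_{(i,\alpha)\in S_q}\sum_j(\alpha_j+1)=(q+N+1)\rho_q .
\]
In case of equality, $(i,\alpha)\in S_q$ also implies
$(i,\alpha+1_j)\in S_{q+1}$ for all $j$. The non-empty set $S_q$ is then stable
under all moves $\alpha\mapsto\alpha+1_j-1_l$ between multi-indices. If $r=1$,
it contains every multi-index of degree $q$, and likewise for $S_{q+1}$.
\end{proof}

\subsection{Localization for big line bundles}

\begin{proof}[Proof of Theorem \ref{thm_main}]
We first reduce \eqref{eq_main1} to the projective case. Since $L$ is big, $X$
is Moishezon, and there is a modification $\pi:\hat X\to X$ with $\hat X$ a
projective manifold \cite[\S2.2]{MM}. Pull-back identifies $H^0(X,L^k)$ with
$H^0(\hat X,\pi^*L^k)$. As $\pi$ is continuous and onto, the Hahn-Banach and
Riesz theorems give a positive measure $\hat\mu$ with $\pi_*\hat\mu=\mu$. The
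Bergman kernel of $(\pi^*h^L,\hat\mu)$ is the pull-back of $B_k$, and $\pi$ is
Lipschitz. So \eqref{eq_main1} on $\hat X$ implies it on $X$.

Assume now that $X$ is projective. Fix a very ample line bundle $A$ and a basis
$u_0,\dots,u_N$ of $H^0(X,A)$. Give $A$ the metric for which
$\sum|u_j|^2=1$. Then $|\langle u(x),u(y)\rangle|=\cos\vartheta_A(x,y)$, where
$\vartheta_A$ is the angle between the images of $x$ and $y$ in $\PP^N$. A
smooth embedding of a compact manifold is bi-Lipschitz, so
\begin{equation}\label{eq_bilip}
 d(x,y)\le C_0\sin\vartheta_A(x,y).
\end{equation}
We may assume $r_k>0$, and we apply Proposition \ref{prop_key} to $V=V_k$. The
space $V^{(1)}$ lies in the image of $H^0(X,L^k\otimes A)$ in $L^2(\mu)$. The
sections of $L^k$ vanishing $\mu$-almost everywhere form a space of dimension
$n_k-r_k$. Multiplication by $u_0$ embeds it into the corresponding space for
$L^k\otimes A$. Hence $\rho_1\le h^0(X,L^k\otimes A)-(n_k-r_k)$, and
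\eqref{eq_key2} gives
\begin{equation}\label{eq_expl}
 \iint|B_k|^2\sin^2\vartheta_A\,d\mu\,d\mu\le h^0(X,L^k\otimes A)-h^0(X,L^k).
\end{equation}
Let $Y$ be the divisor of $u_0$. By the restriction sequence, the right side is
at most $h^0(Y,L^k\otimes A|_Y)$. This is $O(k^{n-1})$ because $\dim Y=n-1$,
see \cite[\S1.2]{Laz}. Together with \eqref{eq_bilip}, this proves
\eqref{eq_main1}.

The second bound in \eqref{eq_main2} follows from the first by Markov's
inequality. The first is trivial for bounded $k$, since $X$ has finite
diameter. If $r_k=n_k$ and $k$ is large, it follows from \eqref{eq_main1} and
$n_k\ge ck^n$.

It remains to treat ample $L$ and $r_k>0$. Choose $m$ such that $A:=L^m$ is
very ample and $H^0(X,L^j)\otimes H^0(X,A)\to H^0(X,L^{j+m})$ is onto for all
$j\ge m$, see \cite[Example 1.2.22]{Laz}. Choose $h^L$ so that it induces the
above metric on $A$. For $k\ge m$, write $k=j+qm$ with $m\le j<2m$. Then
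$V_k=V_j^{(q)}$ and $V_k^{(1)}=V_j^{(q+1)}$. By \eqref{eq_key2} and Lemma
\ref{lem_mac},
\[
 \int\sin^2\vartheta_A\,d\berg\le1-\frac{q+1}{q+N+1}=\frac{N}{q+N+1}
 \le\frac{Nm}{k}.
\]
We conclude by \eqref{eq_bilip}.
\end{proof}

\subsection{The extremal problem on projective space}

\begin{proof}[Proof of Theorem \ref{thm_proj}]
We may take $h^L$ to be the Fubini-Study metric and $\mu$ a probability
measure. Put $u=z/|z|$, so that $V_q=V_0^{(q)}$. By Lemma \ref{lem_mac},
$r_{q+1}/r_q\le n_{q+1}/n_q$, where $n_q=\binom{n+q}{n}$. Apply
\eqref{eq_key1} to $V_k$ and the unit vector
$\big(\binom m\beta^{1/2}u^\beta\big)_{|\beta|=m}$. This gives
\[
 \int\cos^{2m}\vartheta\,d\berg\ge\frac{r_k}{r_{k+m}}\ge\frac{n_k}{n_{k+m}},
\]
which is \eqref{eq_proj1}. For $\mu=v$ we have $|B_k|=n_k\cos^k\vartheta$ and
$\int\cos^{2q}\vartheta(x,y)\,dv(y)=1/n_q$, so equality holds.

Let $\mathcal P_q$ be the space of homogeneous polynomials of degree $q$. For
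every measure,
\begin{equation}\label{eq_down}
 \|s\|^2=\sum_j\|z_js\|^2,\qquad s\in\mathcal P_k .
\end{equation}
So a $(k+1)$-design is also a $k$-design, and has the same kernel $B_k$ as $v$.
Since $\cos^{2k+2}\vartheta(x,\cdot)$ is the squared norm of an element of
$\mathcal P_{k+1}$, equality holds in \eqref{eq_proj2} for such a measure.

Conversely, assume equality in \eqref{eq_proj2}. By Lemma \ref{lem_mac},
$\|\cdot\|_\mu$ is a norm on $\mathcal P_k$ and on $\mathcal P_{k+1}$. By
Proposition \ref{prop_key}, $Q=(n_k/n_{k+1})\,\mathrm{Id}$ on
$\mathcal P_{k+1}$. In terms of dual norms, this says that every linear form
$\xi$ on $\mathcal P_{k+1}$ satisfies
\begin{equation}\label{eq_dual}
 \sum_j\|\xi(z_j\,\cdot)\|_\mu^2=\frac{n_k}{n_{k+1}}\|\xi\|_\mu^2 .
\end{equation}
The same identity holds for $v$.

Let $\lambda$ be the maximum of $\|s\|_\mu^2/\|s\|_v^2$ on $\mathcal P_{k+1}$.
By \eqref{eq_down}, the Hermitian form $\lambda\|s\|_v^2-\|s\|_\mu^2$ is
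non-negative on $\mathcal P_q$ for $q=k,k+1$. Its null spaces $E_q$ satisfy
$E_{k+1}\neq0$ and $z_jE_k\subset E_{k+1}$. For $f\in\mathcal P_q$, put
$\xi_f:=\langle\cdot,f\rangle_v$. Diagonalizing the two products
simultaneously, we see that
\begin{equation}\label{eq_dual2}
 \|\xi_f\|_\mu^2\ge\lambda^{-1}\|\xi_f\|_v^2,\quad
 \text{with equality if and only if } f\in E_q .
\end{equation}
The monomials are $v$-orthogonal, with
$\|z^\alpha\|_v^2=\alpha!\,n!/(n+|\alpha|)!$. Hence
$\xi_f(z_j\,\cdot)=(n+k+1)^{-1}\xi_{\partial_jf}$ for $f\in\mathcal P_{k+1}$.
If $f\in E_{k+1}$, then \eqref{eq_dual} for $\mu$ and for $v$ forces equality
in \eqref{eq_dual2} for each $\partial_jf$. So $\partial_jf\in E_k$, and
$E_{k+1}$ is stable under all the operators $z_i\partial_j$. These act
irreducibly on $\mathcal P_{k+1}$, so $E_{k+1}=\mathcal P_{k+1}$. Comparing
total masses gives $\lambda=1$.
\end{proof}

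\section{On the failure of pointwise localization}\label{sect_nevai}

This section proves Theorem \ref{thm_nevai}. As in \cite[\S4]{BLS}, we modify
the free recurrence on a sparse set of indices. Here, however, each
modification is tuned to an atom of the current measure. A sparse periodic tail
makes the measure finitely supported on a given interval. We then give one
eigenvector a second peak far away, at the cost of a bounded number of new
eigenvalues. Repeating this exhausts the mass because the harmonic series
diverges. The use of Baire's theorem follows the pattern of \cite{SimB}.

\subsection{Jacobi matrices and transfer matrices}

Let $\mathcal A$ be the set of sequences $a=(a_j)_{j\ge1}$ in $[1/4,1]$. Let
$J_a$ be the Jacobi matrix with off-diagonal entries $a_j$ and zero diagonal,
$\mu_a$ its spectral probability measure, and $p_j$ the orthonormal
polynomials. We use the following standard facts, see \cite{Tes}. We have
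$\|J_a\|\le2$, the eigenvalues of $J_a$ are simple, and
$\mu_a(\{x\})=(\sum_jp_j(x)^2)^{-1}$. Each moment of $\mu_a$ is a polynomial in
finitely many $a_j$, so $a\mapsto\mu_a$ is weakly continuous for the product
topology.

The Christoffel-Darboux formula gives, as in \cite[(2.14)]{BLS},
\begin{equation}
 M_k^a(x):=\int(x-y)^2\,d\mu_k^x(y)
 =a_{k+1}^2\,\frac{p_k(x)^2+p_{k+1}(x)^2}{B_k(x,x)} .
\end{equation}
The Nevai condition at $x$ is equivalent to $M_k^a(x)\to0$. Note that
$M_k^a(x)$ is a continuous function of $(a_1,\dots,a_{k+1},x)$.

Put $v_0:=(1,0)^T$ and $v_j:=(p_j(x),a_jp_{j-1}(x))^T$. Then
\[
 v_j=R(a_j,x)\,v_{j-1},\qquad
 R(t,x):=\frac1t\begin{pmatrix}x&-1\\t^2&0\end{pmatrix}\in SL_2(\R).
\]
For $|x|\le2$ and $t\in[1/4,1]$ we have $\|R(t,x)^{\pm1}\|\le10$. If
$S:=\sum_{j\ge0}|v_j|^2$ is finite, then
\begin{equation}\label{eq_S}
 \frac1S\le\mu_a(\{x\})\le\frac2S,\qquad M^a_{j-1}(x)\ge\frac{|v_j|^2}{16S}.
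\end{equation}

A \emph{word} is a finite sequence $w=(t_1,\dots,t_D)$ in $[1/4,1]$. We put
$R(w,x):=R(t_D,x)\cdots R(t_1,x)$.

\begin{lem}\label{lem_steer}
For every compact $\Lambda\subset(-2,2)\setminus\{0\}$, there is $D\ge1$ with
the following property. For any $x\in\Lambda$, any non-zero $y\in\R^2$ and any
line $\ell\subset\R^2$ through $0$, there are words $w^+,w^-$ of length $D$
such that
\[
 R(w^\pm,x)y\in\ell,\qquad|R(w^+,x)y|\ge2|y|,\qquad|R(w^-,x)y|\le|y|/2 .
\]
\end{lem}

We call $w^+$ a \emph{doubling} word and $w^-$ a \emph{halving} word.

\begin{proof}
Choose $t_0\in[1/4,1)$ with $2t_0>\max_\Lambda|x|$. For $t\in[t_0,1]$, the
matrix $R(t,x)$ has eigenvalues $e^{\pm i\theta}$, where $\theta\in(0,\pi)$ and
$2\cos\theta=x/t$. As $t$ varies, $\theta$ covers an interval of length at
least $|x|(t_0^{-1}-1)/2$. So there is $D_0$, independent of $x\in\Lambda$,
such that $R(t,x)^{D_0}$ equals $\mathrm{Id}$ for one value of $t$ and
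$-\mathrm{Id}$ for another. For any non-zero $y,y'$, the function
$t\mapsto\det(R(t,x)^{D_0}y,y')$ therefore vanishes somewhere. Thus any line
can be sent to any line by a word of length $D_0$.

The matrices of the words $(1/4,1/4)$ and $(1/4,1)$ have traces $16x^2-2$ and
$4x^2-17/4$. According as $x^2\ge3/8$ or $x^2\le3/8$, the first or the second
has modulus at least $11/4$. That matrix has real eigenvalues
$\lambda^{\pm1}$ with $|\lambda|\ge2$. Fix $\kappa$ with
$2^\kappa\ge2\cdot10^{2D_0}$. Send $y$ to the expanding (respectively,
contracting) eigenline, apply the two-letter word $\kappa$ times, and send the
result to $\ell$. This proves the lemma with $D=2D_0+2\kappa$.
\end{proof}

We call a periodic $\bar a\in\mathcal A$ a \emph{barrier} over a compact
interval $I$ if its transfer matrix over one period has trace of modulus
greater than $2$ for all $x\in I$.

\begin{lem}\label{lem_barrier}
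Let $x\in(-2,2)\setminus\{0\}$ and $\epsilon>0$. There is a barrier over a
neighborhood of $x$ in which the proportion of entries different from $1$ is at
most $\epsilon$.
\end{lem}

\begin{proof}
The matrix $R(1,x)$ is elliptic, so there is $\kappa$ with
$\|R(1,x)^{-q}\|\le2^\kappa$ for all $q$. Start from a vector $y\neq0$. Apply
$q$ letters equal to $1$, and then $\kappa+1$ doubling words, the last of which
returns to $\R y$. The resulting matrix has a real eigenvalue of modulus at
least $2$. Its trace therefore has modulus greater than $2$, at $x$ and nearby.
Repeat this word periodically, with $q$ large.
\end{proof}

We recall two consequences of Floquet theory \cite[Chapter 7]{Tes} for a
barrier $\bar a$ over $I$. First, if $a$ differs from $\bar a$ in finitely many
places, then $I$ does not meet the essential spectrum of $J_a$. So $\mu_a|_I$
is carried by finitely many eigenvalues. Second, for $x\in I$, the transfer
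matrix over the period following the index $j$ has a contracting eigenline
$\ell_j^s$ and an expanding eigenline $\ell_j^u$. There is $\Gamma\ge1$,
independent of $x\in I$ and of the indices, such that the solutions of
$y_i=R(\bar a_i,x)y_{i-1}$ satisfy
\begin{equation}\label{eq_floq}
 \sum_{i\ge j}|y_i|^2\le\Gamma|y_j|^2\ \text{ if }y_j\in\ell_j^s,\qquad
 \sum_{i=j}^{j'}|y_i|^2\le\Gamma|y_{j'}|^2\ \text{ if }y_j\in\ell_j^u .
\end{equation}
In the second case, $|y_i|\to\infty$ unless $y_j=0$.

\subsection{Eigenvectors with a second peak}

In this subsection $\Lambda$ and $D$ are as in Lemma \ref{lem_steer}, and
$\bar a$ is a barrier over a compact interval $I\subset\Lambda$. It is
essential that the constant $c$ below does not depend on the barrier.

\begin{lem}\label{lem_peak}
There are $c=c(\Lambda)\in(0,1)$ and $D_1=D_1(\Lambda,I,\bar a)$ with the
following property. Let $a$ differ from $\bar a$ in finitely many places, let
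$x\in I$ be an eigenvalue of $J_a$, and let $N\ge1$. Then there is
$a'\in\mathcal A$, differing from $a$ in at most $D_1$ places, all beyond $N$,
such that
\[
 \mu_{a'}(\{x\})\ge c\,\mu_a(\{x\}),\qquad
 M_k^{a'}(x)>c\ \text{ for some }k\ge N .
\]
\end{lem}

\begin{proof}
Let $S=\sum|v_j|^2<\infty$ and $\eta:=(S/\Gamma)^{1/2}\le\sqrt S$. Take
$j_0\ge N$ such that $a_j=\bar a_j$ for $j>j_0$ and $|v_{j_0}|<10^{-D}\eta$.
Keep $a_1,\dots,a_{j_0}$, and continue in five stages. We denote the new
vectors by $v'_j$, and bound the contribution of each stage to
$S':=\sum|v_j'|^2$.

\begin{enumerate}
\item Use a word of length $D$ which ends in $\ell^u_{j_0+D}$. The norms stay
below $\eta$, so the contribution is at most $DS$.
\item Follow $\bar a$ until the norm first reaches $\eta$. It is then at most
$10\eta$. By \eqref{eq_floq}, the contribution is at most $100S$.
\item Apply doubling words as long as the norm at the start of the word is less
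than $\sqrt S$. At most $1+\log_2\sqrt\Gamma$ words are needed. At the index
$j_1$ so reached, $\sqrt S\le|v'_{j_1}|\le10^D\sqrt S$. The starting norms grow
geometrically, so the contribution is at most $2D\,10^{2D}S$.
\item Apply halving words, each ending in the line $\ell^s_j$ of its last index
$j$. Stop after the first one which ends with norm at most $\eta$. At most
$1+\log_2(10^D\sqrt\Gamma)$ words are needed. The starting norms decrease
geometrically, so the contribution is at most $2D\,10^{4D}S$.
\item Follow $\bar a$ forever. By \eqref{eq_floq}, the contribution is at most
$\Gamma\eta^2=S$.
\end{enumerate}

Only stages 1, 3 and 4 alter entries of $a$, and their total length is bounded
in terms of $D$ and $\Gamma$. Moreover $S'\le C_1S$, where $C_1\ge1$ depends
only on $D$. By \eqref{eq_S},
\[
 \mu_{a'}(\{x\})\ge\frac{\mu_a(\{x\})}{2C_1},\qquad
 M^{a'}_{j_1-1}(x)\ge\frac1{16C_1}.
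\]
Since $j_1-1\ge N$, we may take $c=1/(17C_1)$.
\end{proof}

With this constant $c$, and for $N\geq1$ and a compact $F\subset\Lambda$,
define
\[
 Z_N(a):=\{x: M_k^a(x)\le c\text{ for all }k\ge N\},\qquad
 m_{F,N}(a):=\mu_a(F\cap Z_N(a)).
\]
The set of pairs $(a,x)$ with $x\in F\cap Z_N(a)$ is closed, and
$a\mapsto\delta_a\otimes\mu_a$ is weakly continuous. Hence $m_{F,N}$ is upper
semicontinuous for the product topology.

\begin{lem}\label{lem_exh}
Let $a$ differ from $\bar a$ in finitely many places. Let $N,N_0\ge1$ and
$\epsilon,\tau>0$. There is $a'\in\mathcal A$, differing from $a$ in finitely
many places, all beyond $N_0$, such that $m_{I,N}(a')<\tau$ and
\begin{equation}\label{eq_sparse}
 \#\{j\le j':a'_j\ne a_j\}\le\epsilon j'\quad\text{for all }j'.
\end{equation}
\end{lem}

\begin{proof}
Starting from $a^0=a$, we construct $a^{i+1}$ from $a^i$ by Lemma
\ref{lem_peak}. The changes at this step are made beyond
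$\max\{N,N_0,(i+1)D_1/\epsilon\}$, so every $a^i$ satisfies \eqref{eq_sparse}.

The operator $J_{a^i}-J_a$ has rank at most $2iD_1$. A self-adjoint
perturbation of rank $\rho$ increases the rank of the spectral projection of a
compact interval by at most $\rho$. So $J_{a^i}$ has at most $e_i:=e_0+2iD_1$
eigenvalues in $I$, for some $e_0\ge1$, and they carry $\mu_{a^i}|_I$.

Put $m_i:=m_{I,N}(a^i)$, and stop if $m_i<\tau$. Otherwise choose an eigenvalue
$x\in I\cap Z_N(a^i)$ of mass at least $m_i/e_i$. As there are finitely many
atoms in $I$, for large $N'$ the closed set
\[
 F:=\{y\in I:M_k^{a^i}(y)\le c\text{ for }N\le k\le N'\}
\]
has $\mu_{a^i}(F)=m_i$. Apply Lemma \ref{lem_peak} to $x$. Make the changes so
far away that $M_k$ is unchanged for $k\le N'$ and that, by weak continuity,
\[
 \mu_{a^{i+1}}(F)\le m_i+\frac{c\,m_i}{2e_i}.
\]
We have $x\in F$ and $I\cap Z_N(a^{i+1})\subset F\setminus\{x\}$. Therefore
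\[
 m_{i+1}\le\mu_{a^{i+1}}(F)-\mu_{a^{i+1}}(\{x\})
 \le m_i\Big(1-\frac{c}{2e_i}\Big).
\]
Since $\sum1/e_i=\infty$, the process stops after finitely many steps.
\end{proof}

\subsection{Generic failure of the Nevai condition}

Let $\mathcal C\subset\mathcal A$ be the set of sequences satisfying
\eqref{eq_cesaro}, with the metric
\begin{equation}\label{eq_metric}
 \varrho(a,a'):=\sup_{N\ge1}\frac1N\sum_{j=1}^N|a_j-a_j'| .
\end{equation}
This space is complete, and its topology is finer than the product topology.
The sequences which are eventually equal to $1$ are dense in it.

\begin{proof}[Proof of Theorem \ref{thm_nevai}]
Let $a\in\mathcal C$. It has arbitrarily long stretches on which it is
arbitrarily close to $1$. By Weyl's criterion and $\|J_a\|\le2$, the support of
$\mu_a$ is $[-2,2]$. Also $(a_1\cdots a_k)^{1/k}\to1$, so $\mu_a$ is regular in
the sense of Stahl and Totik. A regular measure whose support is an interval is
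Bernstein-Markov \cite[Theorem 3.2.3]{ST}.

Fix $l\ge2$, and let $\Lambda=\Lambda_l:=\{1/l\le|x|\le2-1/l\}$, with its
constant $c=c(\Lambda_l)$. For $N\ge1$ and $\tau>0$, the set
\[
 G(l,N,\tau):=\{a\in\mathcal C:m_{\Lambda_l,N}(a)<\tau\}
\]
is open by semicontinuity. We show that it is dense.

Let $a$ be eventually equal to $1$, and let $\epsilon>0$. By Lemma
\ref{lem_barrier}, we can cover $\Lambda$ by compact intervals
$I_1,\dots,I_s\subset\Lambda$ with barriers $\bar a^1,\dots,\bar a^s$, each
having a proportion at most $\epsilon$ of entries different from $1$. Let
$q_1,\dots,q_s$ be their periods. Choose $N_0$ such that
$\sum q_i\le\epsilon N_0$ and $a_j=1$ for $j>N_0$. Set $a'_j:=a_j$ for
$j\le N_0$.

Suppose that $a'$ has been defined up to the index $N_{i-1}$. Continue it by
$\bar a^i$, and apply Lemma \ref{lem_exh} on $I_i$, with $N_{i-1}$,
$\epsilon/s$, $\tau/s$ in place of $N_0$, $\epsilon$, $\tau$. By
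semicontinuity, there is $N_i>N_{i-1}$ such that $m_{I_i,N}<\tau/s$ for every
sequence sharing the first $N_i$ entries of the result. Keep these entries as
those of $a'$. After the step $i=s$, put $a'_j:=1$ for $j>N_s$.

Then $a'\in G(l,N,\tau)$. For $j'>N_0$, the barriers contribute at most
$\epsilon j'+\sum q_i$ entries different from $1$ in $(N_0,j']$. The
modifications from Lemma \ref{lem_exh} contribute at most $\epsilon j'$ more.
Hence $\varrho(a,a')\le3\epsilon$, which proves density.

It remains to exclude atoms at $x\in\{0,\pm2\}$. For such $x$ and any $T>0$,
the set of $a\in\mathcal C$ with $\sum p_j(x)^2>T$ is open. It contains all the
sequences eventually equal to $1$, since no non-zero orbit of $R(1,x)$ tends to
$0$. So it is dense.

By Baire's theorem, a generic $a\in\mathcal C$ lies in all these sets and in
all the sets $G(l,N,1/i)$, $i\ge1$. For such $a$, the measure $\mu_a$ is
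carried by $\bigcup_l\Lambda_l$, and
$\limsup_kM_k^a(x)\ge c(\Lambda_l)>0$ for $\mu_a$-almost every
$x\in\Lambda_l$. The Nevai condition thus fails $\mu_a$-almost everywhere.
\end{proof}

\section{Applications to Toeplitz operators and determinantal processes}
\label{sect_appl}

We now deduce Theorems \ref{thm_toep} and \ref{thm_var} from the first bound in
\eqref{eq_main2}. Throughout, $\mu$ is admissible in degree $k$.

\subsection{Products and spectra of Toeplitz operators}

\begin{proof}[Proof of Theorem \ref{thm_toep}]
Let $P$ be the orthogonal projection onto $V_k$, and consider the Hankel
operator $H_f:=(1-P)f|_{V_k}$. Then $T_k(fg)-T_k(f)T_k(g)=H_f^*H_g$. By the
reproducing property and \eqref{eq_main2},
\begin{equation}\label{eq_hank}
 \|H_f\|_{\rm HS}^2=\frac12\iint(f(x)-f(y))^2|B_k(x,y)|^2\,d\mu\,d\mu
 \le\frac{Cr_k}{2k}\Lip(f)^2 .
\end{equation}
Since $\Tr|H_f^*H_g|\le\|H_f\|_{\rm HS}\|H_g\|_{\rm HS}$, we obtain
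\eqref{eq_toep1}.

For \eqref{eq_toep2} we use the argument of Laptev and Safarov \cite{LS}. Let
$(s_i)$ be an orthonormal eigenbasis of $T_k(f)$, with eigenvalues $\lambda_i$.
Under the probability measure $|s_i|^2d\mu$, the function $f$ has mean
$\lambda_i$ and variance $\|H_fs_i\|^2$. Taylor's formula at $\lambda_i$ gives
\[
 \Big|\int\Phi(f)\,|s_i|^2\,d\mu-\Phi(\lambda_i)\Big|
 \le\tfrac12\sup|\Phi''|\,\|H_fs_i\|^2 .
\]
Sum over $i$ and apply \eqref{eq_hank}.
\end{proof}

The order $1/k$ in \eqref{eq_toep1} cannot be improved. For the Haar measure of
the unit circle and $f=g=\operatorname{Re}z$, the left side equals
$1/(2(k+1))$.

\subsection{Variation of the weight and concentration}

\begin{proof}[Proof of Theorem \ref{thm_var}]
For a bounded real Borel function $\phi$, put
\[
 F(\phi):=\frac1{r_k}\log\det\Big(\int\langle s_i,s_j\rangle\,e^\phi\,d\mu\Big)_{i,j}.
\]
The measure $e^\phi\mu$ has the same null sets as $\mu$, so it is admissible.
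Denote its Toeplitz operators by $T_k^\phi$. Differentiating the determinant at
$s=t=0$ gives
\begin{equation}\label{eq_der}
\begin{aligned}
 \partial_tF(\phi+tg)&=r_k^{-1}\Tr T^\phi_k(g),\\
 \partial_s\partial_tF(\phi+sf+tg)
 &=r_k^{-1}\Tr\big[T_k^\phi(fg)-T_k^\phi(f)T_k^\phi(g)\big].
\end{aligned}
\end{equation}
The first expression is the integral of $g$ against the diagonal Bergman
measure of $e^\phi\mu$. Put $M:=C/(2k)$. By \eqref{eq_toep1}, the second
expression has modulus at most $M\Lip(f)$, and it lies in $[0,M]$ when $f=g$.
These bounds hold for every $\phi$.

Integrating the mixed derivative along $\phi=sf$, $s\in[0,1]$, gives the second
bound in a). For the first, let $\Psi(t):=F(f+tg)-F(tg)$. The quantity to be
estimated is $|\Psi'(0)|$. Comparing Gram matrices gives
$\inf f\le\Psi\le\sup f$. Also $|\Psi''|\le M$, as $\Psi''$ is a difference of
two numbers in $[0,M]$. By Taylor's formula,
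\[
 2t\,|\Psi'(0)|\le\sup f-\inf f+Mt^2\qquad\text{for all }t>0 .
\]
Optimizing in $t$ proves a).

For b), Andr\'eief's identity shows that the expectation of
$\exp(t\sum_ig(x_i))$ is $\exp(r_kF(tg))$. By \eqref{eq_der} and $F(0)=0$,
\[
 F(tg)\le t\int g\,d\bdiag+\frac{Mt^2}{2}\qquad\text{for all }t\in\R .
\]
Markov's inequality with $t=\pm\delta/M$ bounds each tail by
$\exp(-r_k\delta^2/(2M))=\exp(-k\,r_k\,\delta^2/C)$.
\end{proof}

\end{document}
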